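\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\II}{\mathbf{1}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\cpr}{c_{\mathrm{pr}}}
\newcommand{\cch}{c_{\mathrm{ch}}}
\newcommand{\cpv}{c_{\mathrm{piv}}}
\newcommand{\csp}{c_{\mathrm{sp}}}

\newtheorem{defi}{Definition}[section]
\newtheorem{lemm}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{coro}[defi]{Corollary}
\newtheorem{theo}[defi]{Theorem}

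\title{Scaling limit of critical dynamical percolation\\ on high-dimensional lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider critical dynamical percolation on $\ZZ^d$, where $d$ is large, or $d>6$ and the lattice is sufficiently spread out. Blanc-Renaudie and Hutchcroft have shown that, at a fixed time, a large cluster converges to the continuum random tree with its Brownian embedding. We prove that the whole evolution of a cluster of $n$ vertices converges, on the time scale $n^{-1/2}$, to an explicit reversible Markov process in which embedded trees are pruned and grafted. We then determine how close the system comes to having exceptional times: the probability that the cluster of the origin reaches $n$ vertices during $[0,T]$ is asymptotic to $\kappa T/\log n$, where $\kappa$ is an explicit function of static amplitudes. The waiting time for such a cluster, divided by $\log n$, converges to an exponential variable.
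\end{abstract}

\tableofcontents

\section{Introduction}

In dynamical percolation on $\ZZ^d$, each edge carries a Poisson clock of rate one, and at each ring it is declared open with probability $p$, independently of the past. Take $p=p_c$ and start from equilibrium, so that one sees critical percolation at every fixed time. There are two basic questions about this process. How do large clusters evolve? And how large can they become at atypical times? In high dimensions, Häggström, Peres and Steif \cite{HPS} proved that no infinite cluster ever appears. To our knowledge, neither a scaling limit of the dynamics nor a sharp quantitative form of their theorem was known. This article provides both.

The right time scale is easy to guess. A cluster with $r^2$ vertices resembles a tree whose branches contain about $r$ pivotal edges, so it loses a macroscopic piece after a time of order $1/r$. During that time about $r$ of its boundary edges open, and each leads to a cluster of comparable size with probability about $1/r$. Fragmentation and coalescence should therefore balance on the time scale $1/r$. Theorem~\ref{theo:limit} confirms this, and gives convergence of the process of clusters together with their intrinsic metrics, their masses and their positions in space.

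Since larger clusters evolve faster, a time interval of fixed length involves all scales at once. Theorem~\ref{theo:log} describes the outcome. At a fixed time, the cluster of the origin has at least $n$ vertices with probability of order $n^{-1/2}$. The probability that it does so at some time in $[0,1]$ is asymptotic to $\kappa/\log n$. In particular the largest cluster seen by the origin up to time $T$ is exponentially large in $T$, with a random exponent.

Our starting point is the work of Rossignol \cite{Ros} on critical Erd\H{o}s--Rényi graphs. He obtained the scaling limit of dynamical percolation there, and showed that coalescence is the time reversal of fragmentation in the limit. On the complete graph, clusters merge at a rate which is exactly proportional to the product of their masses. On the lattice the rate depends on their microscopic geometry, and this is the main obstacle. We get around it by showing that fragmentation determines the entire dynamics through \emph{analytic continuation}. If the density of edges which stay open throughout the time window is lowered enough, the process takes place inside a single critical cluster, and can be analysed as a fragmentation. Its law depends analytically on this density, with bounds uniform in $r$, and Vitali's theorem carries the convergence to the true process.

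The law $\kappa/\log n$ is not a formal consequence of the scaling limit, which sees only boundedly many scales. For the upper bound we solve an equation for the limit process exactly, and then put scales in series with the Dirichlet principle. For the lower bound we prove a two-time estimate, with the sharp constant, which is valid far outside the scaling window.

\medskip
{\bf Background.} On the triangular lattice, exceptional times with an infinite cluster do exist \cite{SS}, their dimension was computed in \cite{GPS10}, and the scaling limit of the dynamics was constructed by Garban, Pete and Schramm \cite{GPS18}. On trees, exceptional times are governed by capacities \cite{HPS,Kho}. The critical regular tree is a logarithmically divergent borderline case of that theory, which suggests the order $1/\log n$ in our setting. On the complete graph, besides \cite{Ros}, we mention the work of Roberts and \c{S}eng\"ul \cite{RS}, where the largest component gains only a factor $\log^{1/3}n$ during a unit of time. Recent works on high-dimensional dynamical percolation concern autocorrelation times on tori \cite{EG} and random walk in the evolving environment \cite{ZP}.

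The static scaling limit which we use as an input is due to Blanc-Renaudie and Hutchcroft \cite{BH}; see also \cite{CCHS,CCFK}. Pruning of continuum trees, and its time reversal by grafting, were developed in \cite{AP,ADV,AD,ADH}, and our limit is built with these tools. It differs from the prune-and-regraft process of \cite{EW}, which preserves the total mass.

\section{Notation and Background}

\subsection{General notation}

Two distinct points of $\ZZ^d$ are joined by an edge when their $\ell^1$ distance is at most $L$. \emph{Throughout, either $L=1$ and $d$ is sufficiently large, or $d>6$ and $L$ is sufficiently large.} Apart from $d>6$, this assumption is used only through \eqref{eq:tau}--\eqref{eq:IIC} and Theorem~\ref{theo:static}.

We write $\Delta$ for the degree, $J(x)=\II\{x\sim0\}$ and $\Lambda_R=[-R,R]^d\cap\ZZ^d$. The letters $c$ and $C$ denote positive constants which may change from line to line. We shall use the following form of the \emph{BKR inequality} \cite{Rei}. If the edges carry independent variables taking finitely many values, then the probability that events $E_1,\dots,E_k$ are witnessed by pairwise disjoint finite sets of edges is at most $\prod_i\PP(E_i)$.

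\subsection{Percolation and dynamical percolation}

Under $\PP_p$, edges are open independently with probability $p$. Let $\calC$ be the cluster of the origin, $|\calC|$ its number of vertices, $\tau_p(x)=\PP_p(0\leftrightarrow x)$, $\tau=\tau_{p_c}$ and $\chi(p)=\EE_p|\calC|$. For $v\notin S$, let $\chi_p^S(v)$ be the expected size of the cluster of $v$ when the vertices of $S$ are deleted. The following facts are known:
\begin{gather}
\tau_p(x)\le C(1+|x|)^{2-d}e^{-c\sqrt{p_c-p}\,|x|}\quad\text{for }p\le p_c,\label{eq:tau}\\
c\le (p_c-p)\chi(p)\le C\quad\text{for }p<p_c,\label{eq:chi}\\
\PP_p(|\calC|\ge n)\le C\bigl(n^{-1/2}+(p-p_c)_+\bigr),\label{eq:tail}\\
\lim_{p\uparrow p_c}\chi_p^S(0)/\chi(p)\ \text{ exists for every finite }S\not\ni0.\label{eq:IIC}
\end{gather}
See \cite{Hara,HHS,HMS} for \eqref{eq:tau}, \cite{AN} for \eqref{eq:chi} and \cite{BA,Hut} for \eqref{eq:tail}. For \eqref{eq:IIC}, it is shown in \cite{HJ} and \cite[Theorem~1.1]{HHH} that $\chi(p)^{-1}\sum_x\PP_p(E,\,0\leftrightarrow x)$ converges for every cylinder event $E$; take for $E$ the event that all edges touching $S$ are closed.

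From \eqref{eq:tau} and \eqref{eq:tail} we get
\begin{equation}\label{eq:conv}
\tau*\tau(x)\le C(1+|x|)^{4-d},\qquad \tau*\tau*\tau(x)\le C(1+|x|)^{6-d},\qquad \EE_{p_c}[|\calC|\wedge n]\le C\sqrt n .
\end{equation}
We also use the tree-graph inequalities \cite{AN}:
\begin{equation}\label{eq:treegraph}
\PP_p(x\leftrightarrow y\leftrightarrow z)\le\sum_w\tau_p(x-w)\tau_p(y-w)\tau_p(z-w),\qquad \EE_p|\calC|^3\le3\chi(p)^5 .
\end{equation}

Let $(\omega_t)_{t\ge0}$ be the stationary dynamical percolation at $p_c$, with rate one and right-continuous paths. Let $\calC_t$ be the cluster of the origin in $\omega_t$, and call
\[\calW_T:=\bigcup_{0\le t\le T}\calC_t\]
the \emph{swept set}. If $g$ is square integrable, with Fourier--Walsh coefficients $\hat g(S)$, then
\begin{equation}\label{eq:Fourier}
\EE[g(\omega_0)g(\omega_t)]=\sum_S\hat g(S)^2e^{-t|S|}.
\end{equation}

\subsection{Embedded measured metric spaces}

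Let $\XX$ be the set of isomorphism classes of $(X,\dist,\rho,\mu,\phi)$, where $(X,\dist)$ is a compact metric space, $\rho\in X$ is a root, $\mu$ is a finite measure and $\phi:X\to\RR^d$ is continuous. To compare two such objects, embed them isometrically in a metric space $Z$ and take the maximum of three quantities: the distance between the roots, the Prokhorov distance between the measures, and the Hausdorff distance in $Z\times\RR^d$ between the graphs of the maps. The infimum over embeddings is a separable metric on $\XX$, which induces the rooted Gromov--Hausdorff--Prokhorov-function topology. A convergent sequence and its limit can be realized in a single space $Z$. The \emph{height} of $X$ is $\sup_x\dist(\rho,x)$. The space $D([0,T],\XX)$ of càdlàg paths carries the Skorokhod topology.

\subsection{Brownian trees and pruning}

For $\lambda\in\RR$, let $\bN^\lambda$ be the $\sigma$-finite excursion measure of the continuum tree $\calU$ with branching mechanism $u^2/2-\lambda u$, and put $\bN=\bN^0$. The tree has a root $\rho$, a length measure $\ell$ and a mass measure $\mu$, with total mass $\sigma$. Given the tree, $\phi$ is Brownian motion indexed by it, started from $0$, with covariance $d^{-1}\mathrm{Id}$. The ball $\calU_h$ of radius $h$ around $\rho$ is compact, and so is $\calU$ when $\lambda\le0$. We use the following facts from \cite{ADV,AD,ADH}; for the last one see in particular \cite[Theorem~3.1]{ADH}.
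\begin{enumerate}[(B1)]
\item The law of $\calU_h$ under $\bN^\lambda$ has density $\exp(\lambda Z_h-\lambda^2\mu(\calU_h)/2)$ with respect to its law under $\bN$, where $Z_h$ is the local time at height $h$.
\item For $\theta>0$, $\bN^\lambda[1-e^{-\theta\sigma}]=\lambda+\sqrt{\lambda^2+2\theta}$. Also $\bN^\lambda[1-e^{-\theta\mu(\calU_h)}]=w(h)$, where $w'=\theta+\lambda w-w^2/2$ and $w(0)=0$. Trees of height at least $1$ have finite $\bN^\lambda$-measure.
\item Under $\bN^\lambda$, \emph{prune at rate $\beta$}: cut the tree at a Poisson set of intensity $\beta\ell$ and keep the part containing the root. This part has law $\bN^{\lambda-\beta}$. Given it, the removed subtrees and their points of attachment form a Poisson set of intensity $\beta\,\mu(dx)\,\bN^\lambda(d\calU)$.
\end{enumerate}
The embedding of a subtree attached at $x$ is of course translated by $\phi(x)$.

\subsection{Marks and continuum dynamical percolation}

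Fix $T>0$. A \emph{mark} is a subset of $[0,T]$ with a càdlàg indicator function. It stands for the set of times at which an edge is open. Let $\nu$ be a finite measure on marks, carried by intervals other than $[0,T]$; the empty interval is allowed. Under $\bN^{\lambda,\nu}$, the tree $\calU$ has law $\bN^\lambda$ and carries a Poisson set of pairs $(y,m)$ of intensity $\ell\otimes\nu$. Define
\[
I(x):=\bigcap_{(y,m):\ y\in[\rho,x)}m,\qquad X_t:=\{x:t\in I(x)\},\qquad W:=\bigcup_{t\le T}X_t ,
\]
an empty intersection being $[0,T]$. Each $X_t$ is a closed subtree containing $\rho$, and we equip it with the restrictions of $\dist$, $\mu$ and $\phi$.

\begin{defi}
Let $\nu_T:=\int_0^T(\delta_{[0,t)}+\delta_{[t,T]})\,dt$ and $\bQ_T^\alpha:=\bN^{T+\alpha,\nu_T}$. \textbf{Continuum dynamical percolation} is the process $X=(X_t)_{t\le T}$ under $\bQ_T:=\bQ_T^0$.
\end{defi}

Thus $\calU$ is supercritical. It plays the role of the cluster formed by the edges which are open at some time.

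\subsection{The scaling limit of the critical cluster}

For a finite connected graph $G$, let $\dist_G$ be the graph distance and let $\dist_G^{\mathrm{piv}}(x,y)$ be the number of bridges separating $x$ from $y$. The following is the scaling limit theorem of the preprint \cite{BH}, in its Gromov--Hausdorff--Prokhorov-function form, with our parametrization of the scale.

\begin{theo}[\cite{BH}]\label{theo:static}
There are positive constants $\cpr,\cch,\cpv,\csp$ such that the following holds. For a finite connected subgraph $G\ni0$ of the lattice, let $[G]_r\in\XX$ be $G$ with root $0$, metric $\dist_G/(\cch r)$, mass $r^{-2}$ at each vertex, and embedding $x\mapsto x/(\csp\sqrt r)$. For every $\delta>0$, as $r\to\infty$,
\[\cpr r\,\PP_{p_c}(|\calC|\ge\delta r^2)\to\bN(\sigma\ge\delta)=\sqrt{2/(\pi\delta)} .\]
Conditionally on $|\calC|\ge\delta r^2$, the law of $[\calC]_r$ converges to $\bN(\,\cdot\mid\sigma\ge\delta)$, and
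\begin{equation}\label{eq:piv}
\max_{x,y\in\calC}\left|\frac{\dist_\calC(x,y)}{\cch r}-\frac{\dist^{\mathrm{piv}}_\calC(x,y)}{\cpv r}\right|\longrightarrow0\quad\text{in probability.}
\end{equation}
\end{theo}

The units of time and of edge density at scale $r$, and the constant $\kappa$, are
\begin{equation}\label{eq:units}
t_r:=\frac1{(1-p_c)\cpv r},\qquad \eps_r:=\frac{p_c}{\cpv r}=p_c(1-p_c)t_r,\qquad\kappa:=\frac{2(1-p_c)\cpv}{\cpr}.
\end{equation}

\section{Main results}

\subsection{General results: the continuum process}

\begin{theo}\label{theo:continuum}
Let $T>0$. The following holds under $\bQ_T$.
\begin{enumerate}[(i)]
\item Almost everywhere, $W$ is bounded and $X\in D([0,T],\XX)$.
\item $X$ is a stationary, reversible Markov process with marginal $\bN$. Its transition over a time $s$ is as follows: prune at rate $s$, then graft on what remains a Poisson set of trees of intensity $s\,\mu(dx)\,\bN(d\calU)$.
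\item For $\theta>0$, the number $u=\bQ_T[1-e^{-\theta\mu(W)}]$ is the unique positive solution of
\begin{equation}\label{eq:Lambert}
u\log\bigl(u/\sqrt{2\theta}\bigr)=T .
\end{equation}
\item For $a,b\ge0$, we have $\bQ_T\bigl[1-e^{-(a^2\mu(X_0)+b^2\mu(X_T))/2}\bigr]=\sqrt{(T+a+b)^2-2ab}-T$.
\end{enumerate}
\end{theo}

\subsection{Main results for the lattice}

Call \emph{test function} a bounded continuous function on $D([0,T],\XX)\times(0,\infty)$ which, for some $\delta>0$, vanishes when its second argument is less than $\delta$.

\begin{theo}[Scaling limit]\label{theo:limit}
Let $T>0$ and $X^r:=([\calC_{t\,t_r}]_r)_{t\le T}$. For every test function $F$,
\[
\cpr r\,\EE\bigl[F\bigl(X^r,\,r^{-2}|\calW_{Tt_r}|\bigr)\bigr]\xrightarrow[r\to\infty]{}\bQ_T\bigl[F(X,\mu(W))\bigr].
\]
In particular, conditionally on $|\calC_0|\ge r^2$, the process $X^r$ converges in distribution in $D([0,T],\XX)$ to $X$ under $\bQ_T(\,\cdot\mid\mu(X_0)\ge1)$.
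\end{theo}

\begin{theo}[Large clusters at atypical times]\label{theo:log}
For every $T>0$, as $n$ and $R$ go to infinity,
\[
\PP\Bigl(\max_{t\le T}|\calC_t|\ge n\Bigr)\sim\PP(|\calW_T|\ge n)\sim\frac{\kappa T}{\log n},
\qquad
\PP(\exists t\le T:\ \calC_t\not\subset\Lambda_R)\sim\frac{\kappa T}{4\log R}.
\]
Moreover, if $H_n:=\inf\{t:|\calC_t|\ge n\}$, then $H_n/\log n$ converges in distribution to an exponential variable of rate $\kappa$.
\end{theo}

The constant can be written in classical terms. Theorem~\ref{theo:static} and \eqref{eq:moments} below give $\PP_{p_c}(|\calC|\ge n)\sim an^{-1/2}$ with $a=\sqrt{2/\pi}/\cpr$, and $\chi(p)\sim A/(p_c-p)$ with $A=p_c/(\cpr\cpv)$. Hence
\[\kappa=\pi\,p_c(1-p_c)\,a^2/A .\]

\begin{coro}\label{coro}
\begin{enumerate}[(i)]
\item $\PP(|\calC_{s_n}|\ge n\mid|\calC_0|\ge n)$ tends to $1$ if $s_n\sqrt n\to0$, and to $0$ if $s_n\sqrt n\to\infty$.
\item For $x>0$, $\PP(\max_{t\le T}|\calC_t|\le e^{xT})\to e^{-\kappa/x}$ as $T\to\infty$.
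\item Let $\psi\ge1$ be nondecreasing and tend to infinity. The event that $|\calC_t|\ge e^{\psi(t)}$ for arbitrarily large $t$ has probability one if $\int^\infty dt/\psi(t)=\infty$, and probability zero otherwise.
\end{enumerate}
\end{coro}

\subsection{Plan of the rest of the article}

Section~\ref{sec:tools} contains two tools. Theorem~\ref{theo:continuum} is proved in section~\ref{sec:cont}. Section~\ref{sec:frag} treats fragmentation of the critical cluster, and section~\ref{sec:dyn} deduces Theorem~\ref{theo:limit} by analytic continuation. Theorem~\ref{theo:log} and Corollary~\ref{coro} are proved in section~\ref{sec:log}. Section~\ref{sec:persp} lists some questions.

\section{Preliminary results and tools}\label{sec:tools}

\subsection{Long cycles}

Closing an edge which is not a bridge may lengthen distances. The next lemma will show that this effect is negligible.

\begin{lemm}\label{lemm:cycles}
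Fix $\delta>0$. Under $\PP_{p_c}(\,\cdot\mid|\calC|\ge\delta r^2)$, with probability tending to one, $\calC$ contains no cycle of length at least $k:=r/\log^2r$.
\end{lemm}

\begin{proof}
Call such a cycle long, and take $R=ck^{1/d}$ with $|\Lambda_R|\le k/2$. If $0$ lies on a long open cycle, there are at least $k^2/4$ pairs $(x,y)$, with $x\notin\Lambda_R$, for which $0\leftrightarrow x$, $x\leftrightarrow y$ and $y\leftrightarrow0$ occur disjointly. By Markov's inequality, BKR and \eqref{eq:conv}, this has probability at most
\[4k^{-2}\sum_{x\notin\Lambda_R}\tau(x)\,\tau*\tau(x)\le Ck^{-2}R^{6-d}=o(r^{-2}).\]
Fix $M$. As in \cite{Sap}, retaining each open edge with probability $1-1/r$ shows that the intrinsic ball of radius $Mr$ has expected size at most $(1-1/r)^{-Mr}\chi((1-1/r)p_c)\le Cr$. If a long cycle meets this ball, a shortest path from $0$ to the cycle shares no edge with it. By BKR this has probability $o(1/r)$. We conclude with Theorem~\ref{theo:static}: the conditioning event has probability of order $1/r$, and the height of $[\calC]_r$ is tight under the conditioning.
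\end{proof}

\subsection{Hitting times of reversible chains}

Let $(Y_t)$ be a stationary reversible Markov chain on a finite set, with generator $\mathcal L$. Put $\calE(f,g)=-\EE[g\,\mathcal Lf]$ and $\calE_\lambda(f,g)=\calE(f,g)+\lambda\EE[fg]$. The following is classical.

\begin{lemm}\label{lemm:cap}
Let $H$ be the hitting time of a set $A$, let $\lambda>0$ and let $h(y)=\EE[e^{-\lambda H}\mid Y_0=y]$.
\begin{enumerate}[(i)]
\item If $g=1$ on $A$, then $\calE_\lambda(h,g)=\calE_\lambda(h,h)=\lambda\EE[h]\le\calE_\lambda(g,g)$.
\item If $g=0$ outside $A$, then $\EE[g]^2\le\lambda\EE[h]\int_0^\infty e^{-\lambda t}\,\EE[g(Y_0)g(Y_t)]\,dt$.
\end{enumerate}
\end{lemm}

\begin{proof}
Since $(\lambda-\mathcal L)h$ vanishes outside $A$, the number $\calE_\lambda(h,g)$ depends only on $g|_A$. Taking $g=1$ gives the equalities in (i), and the inequality follows by Cauchy--Schwarz. For (ii), apply Cauchy--Schwarz to $\EE[g]=\EE[hg]=\calE_\lambda(h,(\lambda-\mathcal L)^{-1}g)$.
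\end{proof}

\section{Proofs of the results for the continuum process}\label{sec:cont}

\subsection{Decomposition of the swept tree}

\begin{lemm}\label{lemm:restrict}
For $0\le s\le s'\le T$, the process $(X_{s+t})_{t\le s'-s}$ under $\bQ_T^\alpha$ has the law of $X$ under $\bQ^\alpha_{s'-s}$.
\end{lemm}

\begin{proof}
The marks disjoint from $[s,s']$ have $\nu_T$-mass $T-(s'-s)$. By (B3), pruning at these marks leaves a tree of law $\bN^{s'-s+\alpha}$. The marks containing $[s,s']$ play no role, and the traces of the other ones on $[s,s']$ have a translate of $\nu_{s'-s}$ as their intensity.
\end{proof}

Let $K$ be the tree $\calU$ pruned at all its marks. Since $\nu_T$ has mass $2T$, the law of $K$ under $\bQ_T^\alpha$ is $\bN^{\alpha-T}$. Given $K$, the removed subtrees, together with the marks at their roots, form a Poisson set of intensity
\begin{equation}\label{eq:decomp}
\mu(dx)\,\nu_T(dm)\,\bQ_T^\alpha(d\calU).
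\end{equation}
A subtree with root mark $m$ contributes to $W$ the part which it sweeps during $m$.

\begin{lemm}\label{lemm:ODE}
Fix $\theta>0$. The function $u_\alpha(T):=\bQ_T^\alpha[1-e^{-\theta\mu(W)}]$ is real-analytic in $\alpha$, and $u_0(T)$ solves \eqref{eq:Lambert}. Under $\bQ_T$, the set $W$ is almost everywhere bounded.
\end{lemm}

\begin{proof}
The function $u_\alpha$ is finite by (B2), and nondecreasing by Lemma~\ref{lemm:restrict}. Under $\nu_T$ the length of $m$ has density $2$ on $[0,T]$. Hence \eqref{eq:decomp}, Lemma~\ref{lemm:restrict} and (B2) give, with $y(T)=\int_0^Tu_\alpha(s)\,ds$,
\begin{equation}\label{eq:ODE}
u_\alpha(T)=\bN^{\alpha-T}\bigl[1-e^{-\sigma(\theta+2y(T))}\bigr]=\alpha-T+\sqrt{(\alpha-T)^2+2\theta+4y(T)} .
\end{equation}
This is an analytic differential equation for $y\ge0$ with $y(0)=0$, so its solution is analytic in $\alpha$. For $\alpha=0$ it reads $u^2+2Tu=2\theta+4y$. Differentiating gives $u'=u/(u+T)$, so $T/u-\log u$ is constant. Since $u(0)=\sqrt{2\theta}$, we get \eqref{eq:Lambert}.

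Now let $v(T)=\bQ_T(W\text{ is unbounded})$, which is finite and nondecreasing. The tree $K$ is compact, and only finitely many subtrees in \eqref{eq:decomp} have height at least $1$. So $W$ is unbounded exactly when one of them contributes an unbounded set. Therefore $v$ satisfies \eqref{eq:ODE} with $\alpha=\theta=0$. It follows that $v$ is continuous, that $v(0)=0$, and that $T/v-\log v$ is constant on the interval $\{v>0\}$. If this interval were nonempty, that expression would tend to $+\infty$ at its left endpoint. Thus $v=0$.
\end{proof}

We shall use the following observation twice. Let $\xi_1,\dots,\xi_k$ be an $\eps$-net of a compact tree, chosen independently of the marks. Let $\eta_i$ be the point of $[\rho,\xi_i]$ at distance $4\eps$ from $\xi_i$, or $\eta_i=\rho$ if there is no such point. If $\dist(x,\xi_i)\le\eps$, then $\eta_i\in[\rho,x]$, and so $I(x)\subset I(\eta_i)$. Hence, for all $t$,
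\begin{equation}\label{eq:net}
X_t\text{ is within Hausdorff distance }5\eps\text{ of }\{\eta_i:t\in I(\eta_i)\}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{theo:continuum}]
Lemma~\ref{lemm:ODE} gives (iii) and the boundedness of $W$. Apply \eqref{eq:net} in $\calU_h$, for a large integer $h$, and use the uniform continuity of $\phi$. It shows that the graph of $\phi|_{X_t}$, as a function of $t$, is a uniform limit of càdlàg step functions. For $\mu$-almost every $x$ there are finitely many marks on $[\rho,x)$, so $t\mapsto\mu|_{X_t}$ is càdlàg in total variation, by dominated convergence. This proves (i).

Stationarity and the marginal law are given by Lemma~\ref{lemm:restrict}. Reversibility follows from the invariance of $\nu_T$ under $t\mapsto T-t$, up to endpoints of intervals. Now fix $t$, and apply (B3) to the marks which do not contain $t$. Given $X_t$, the future is determined by the marks $[0,s)$, $s>t$, lying on $X_t$, and by the subtrees cut off at marks $[s,T]$, $s>t$. The past is determined by the marks $[s,T]$, $s\le t$, lying on $X_t$, and by the subtrees cut off at marks $[0,s)$, $s\le t$. These two collections are conditionally independent, which is the Markov property. Between times $t$ and $t+s$, the marks of the first collection prune $X_t$ at rate $s$, and its subtrees become attached with intensity $s\,\mu(dx)$. The part of such a subtree present at time $t+s$ has law $\bN$. This proves (ii).

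Finally, given $K$, the trees $X_0$ and $X_T$ are obtained by two independent graftings of intensity $T\mu\otimes\bN$. So the left side of (iv) is $\bN^{-T}[1-e^{-\theta\sigma}]$ with $\theta=(a^2+b^2)/2+T(a+b)$, and (B2) gives the result.
\end{proof}

\subsection{Analyticity in the drift}

\begin{lemm}\label{lemm:analytic}
Let $h,\delta>0$. Let $Y$ be a bounded measurable function of the marked ball $\calU_h$ which vanishes unless $S:=\mu(\calU_h)\ge\delta$. Then $\lambda\mapsto\bN^{\lambda,\nu}[Y]$ is real-analytic on $\RR$.
\end{lemm}

\begin{proof}
By (B1), this function is the restriction to $\RR$ of $z\mapsto\bN^{0,\nu}[Ye^{zZ_h-z^2S/2}]$. The integrand is entire, so it suffices to bound its $L^1$ norm locally uniformly in a complex neighbourhood of $\RR$. If $z=\lambda+iy$ and $y^2/2\le\theta$, this norm is at most
\[\|Y\|_\infty\,\bN^\lambda[e^{y^2S/2};S\ge\delta]\le\|Y\|_\infty(1-e^{-\theta\delta})^{-1}\,\bN^\lambda[e^{\theta S}-1].\]
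The solution $w(h)$ in (B2) is analytic in $(\theta,\lambda)$ near $\{0\}\times\RR$. The Laplace transform of a positive measure converges up to its first real singularity, so the formula for $w(h)$ in (B2) extends to small negative $\theta$. Thus the right side above is bounded for small $\theta>0$, locally uniformly in $\lambda$.
\end{proof}

\section{Proof of convergence for fragmentation}\label{sec:frag}

In this section the dynamics takes place inside one critical cluster. Given $\calC$, of law $\PP_{p_c}$, give its edges independent marks of law $\pi^r$. Let $\calC_t^r$ be the cluster of $0$ formed by the edges whose mark contains $t$, and let $\calW^r=\bigcup_{t\le T}\calC_t^r$. Call an edge \emph{unstable} if its mark is not $[0,T]$.

\begin{prop}\label{prop:frag}
Suppose that the restriction of $\cpv r\,\pi^r$ to marks other than $[0,T]$ converges in total variation to a finite measure $\nu$ carried by intervals. Then, for every test function $F$,
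\[\cpr r\,\EE\bigl[F\bigl(([\calC_t^r]_r)_{t\le T},\,r^{-2}|\calW^r|\bigr)\bigr]\to\bN^{0,\nu}[F(X,\mu(W))].\]
\end{prop}

\begin{proof}
Since $\calW^r\subset\calC$, we may condition on $|\calC|\ge\delta r^2$. By Theorem~\ref{theo:static}, Lemma~\ref{lemm:cycles} and Skorokhod's representation theorem, we may then replace $\calC$ by deterministic graphs $G_r$ with three properties: $[G_r]_r$ converges, inside a common space $Z$, to a compact tree $\calU$ of positive mass; the maximum in \eqref{eq:piv} tends to zero; and all cycles of $G_r$ are shorter than $r/\log^2r$. In particular $G_r$ has $O(r^2)$ vertices and diameter $O(r)$. We shall couple the marks on $G_r$ and on $\calU$ so that the two processes are uniformly close.

\smallskip
\emph{Step 1: finitely many points.} For $x\in G_r$, put $I_r(x)=\{t:x\in\calC_t^r\}$. Let $\tilde I_r(x)\supset I_r(x)$ be the intersection of the marks of the bridges separating $x$ from $0$. Fix a geodesic from $0$ to $x$ and, for each of its edges $e$ which is not a bridge, a cycle through $e$. If $I_r(x)\ne\tilde I_r(x)$, then some such $e$ is unstable and its cycle contains another unstable edge, since otherwise all these edges can be bypassed at all times. Thus
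\[\max_x\PP(I_r(x)\ne\tilde I_r(x))\le Cr\cdot\frac{r}{\log^2r}\cdot\frac{C}{r^2}\to0 .\]

Suppose that $x_i^r\in G_r$ converges to $\xi_i\in\calU$, for $i\le k$. For nonempty $S\subset\{1,\dots,k\}$, the number of bridges separating $0$ from all the $x_i^r$, $i\in S$, is
\[\min_{i,j\in S}\tfrac12\bigl(\dist^{\mathrm{piv}}(0,x_i^r)+\dist^{\mathrm{piv}}(0,x_j^r)-\dist^{\mathrm{piv}}(x_i^r,x_j^r)\bigr).\]
Divided by $\cpv r$, it converges to $\ell(\bigcap_{i\in S}[\rho,\xi_i])$. By inclusion--exclusion, the analogous convergence holds for the bridges separating $0$ from \emph{exactly} the points with indices in $S$. These sets of bridges are disjoint, and Poisson approximation on each of them gives
\begin{equation}\label{eq:TV}
(I_r(x_i^r))_{i\le k}\longrightarrow(I(\xi_i))_{i\le k}\quad\text{in total variation.}
\end{equation}

\emph{Step 2: distances.} Fix a geodesic for each pair of vertices of $G_r$. Each one contains $j$ or more unstable edges with probability at most $C^j/j!$. So, with probability tending to one, none contains more than $\log r$ of them. Assume this. Let $x,y\in\calC_t^r$, and let $\gamma$ be their geodesic. Removing the edges which are closed at time $t$ splits $\gamma$ into at most $1+\log r$ segments. A simple path from $x$ to $y$ in $\calC_t^r$ moves between these segments by excursions away from $\gamma$. Each excursion forms a cycle with a part of $\gamma$, so its length is at most $r/\log^2r$. Among these excursions, choose a chain which leads from the first segment to the last and visits each segment at most once. We obtain
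\[\dist_{G_r}(x,y)\le\dist_{\calC_t^r}(x,y)\le\dist_{G_r}(x,y)+r/\log r .\]
We may therefore equip all the $\calC_t^r$ with the metric of $G_r$, and view them as subsets of $Z$.

\smallskip
\emph{Step 3: Hausdorff distance.} Fix $\eps>0$, and take $\xi_i,\eta_i$ as in \eqref{eq:net}. Choose $x_i^r\to\xi_i$; for large $r$ these points form a $2\eps$-net of $[G_r]_r$. Let $y_i^r$ be the vertex at rescaled distance $4\eps+O(1/r)$ from $x_i^r$ on a geodesic to $0$, or $y_i^r=0$ if the geodesic is too short. Then $y_i^r\to\eta_i$, because geodesics in $\calU$ are unique. A bridge separating $0$ from $y_i^r$ also separates $0$ from $x_i^r$, and it is at distance more than $3\eps$ from $x_i^r$. It therefore separates $0$ from every $x$ within $2\eps$ of $x_i^r$, and for such $x$ we have $I_r(x)\subset\tilde I_r(y_i^r)$. Consider the event
\begin{equation}\label{eq:good}
\tilde I_r(y_i^r)=I_r(y_i^r)=I(\eta_i)\quad\text{for all }i.
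\end{equation}
On this event, by \eqref{eq:net}, the Hausdorff distance between $\calC_t^r$ and $X_t$ is at most $12\eps$ for all $t$, when $r$ is large. The graphs of the embeddings of $[G_r]_r$ converge to the graph of the uniformly continuous map $\phi$. So the graphs of their restrictions to $\calC_t^r$ and $X_t$ are also uniformly close, with an error which vanishes as $r\to\infty$ and then $\eps\to0$.

\smallskip
\emph{Step 4: measures.} Cover a neighbourhood of $\calU$ in $Z$ by finitely many disjoint Borel cells $B$, with diameter at most $\eps$ and $\mu$-null boundary. Let $\bar\mu_r$ and $\bar\mu$ be the normalized mass measures. Take $k$ independent pairs $(z_j^r,\zeta_j)$ with marginals $\bar\mu_r$ and $\bar\mu$, such that $z_j^r\to\zeta_j$ almost surely. Given these points, use Step~1 to couple the marks so that, with probability tending to one, \eqref{eq:good} holds and $I_r(z_j^r)=I(\zeta_j)$ for all $j$. On each side, the marks remain independent of the sampled points.

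The indicator of an interval is a difference of indicators of two half-lines. The Dvoretzky--Kiefer--Wolfowitz inequality, applied given the marks, therefore yields
\[\EE\sup_{t\le T}\Bigl|\bar\mu(B\cap X_t)-\frac1k\#\{j:\zeta_j\in B,\ t\in I(\zeta_j)\}\Bigr|\le\frac C{\sqrt k}.\]
The same bound holds on $G_r$ up to $o(1)$, because by \eqref{eq:TV} the expected $\bar\mu_r$-mass of the vertices for which $I_r(x)$ is not an interval tends to zero. With probability tending to one, the two empirical counts agree for all $B$ and $t$. The masses of $\calW^r$ and $W$ are compared in the same way, by counting the sampled points whose set of times is nonempty. Letting $r\to\infty$, then $k\to\infty$, then $\eps\to0$ ends the proof.
\end{proof}

\section{From fragmentation to dynamical percolation}\label{sec:dyn}

\subsection{A complex deformation of the dynamics}

Fix $T$. Let $\pi_0$ be the law of the mark $\{t\le T:e\text{ is open in }\omega_{t\,t_r}\}$ of an edge $e$. An open edge closes at rate $1-p_c$, and a closed edge opens at rate $p_c$. So by \eqref{eq:units}, in total variation,
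\begin{equation}\label{eq:pi0}
\pi_0=(p_c-T\eps_r)\,\delta_{[0,T]}+(1-p_c-T\eps_r)\,\delta_\emptyset+\eps_r\nu_T+O(r^{-2}).
\end{equation}
For complex $z$ with real part in $\mathcal I:=(-T-2,1)$, define
\[\pi_z:=\pi_0+z\eps_r\,(\delta_{[0,T]}-\delta_\emptyset).\]
For real $\alpha\in\mathcal I$ and large $r$, $\pi_\alpha$ is a probability measure. Under $\PP^\alpha$ the edges of the lattice have independent marks of law $\pi_\alpha$, and we write $X^r$ and $\calW$ for the rescaled process of clusters and for the swept set. The true dynamics is $\PP^0$. The edges which are open at some time have density $p_c+(T+\alpha)\eps_r+O(r^{-2})$. Hence, by \eqref{eq:tail},
\begin{equation}\label{eq:Wtail}
\PP^\alpha(|\calW|\ge n)\le C(n^{-1/2}+r^{-1}),\qquad\alpha\in\mathcal I .
\end{equation}

\begin{lemm}\label{lemm:sub}
If $\alpha\in\mathcal I$ and $\alpha<-T$, then $\cpr r\,\EE^\alpha[F(X^r,r^{-2}|\calW|)]\to\bQ_T^\alpha[F(X,\mu(W))]$ for every test function $F$.
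\end{lemm}

\begin{proof}
For large $r$, \eqref{eq:pi0} allows us to write $\pi_\alpha=(1-p_c)\delta_\emptyset+p_c\pi^r$ with a probability measure $\pi^r$. It satisfies the hypothesis of Proposition~\ref{prop:frag} with $\nu=\nu_T+|T+\alpha|\delta_\emptyset$. By (B3), pruning at the empty marks turns $\bN^{0,\nu}$ into $\bQ_T^\alpha$.
\end{proof}

The next lemma is the key to the continuation. Complex edge weights are used in \cite{Kes}, and comparing parameters along an exploration is a familiar device, see for instance \cite{DM}. The point here is that the cost of the imaginary part is quadratic.

\begin{lemm}\label{lemm:complex}
Let $Y$ be a bounded measurable function of $(X^r,|\calW|)$ which is constant on $\{|\calW|>n\}$. Then $\alpha\mapsto\EE^\alpha[Y]$ is a polynomial, and its value at $z=\alpha+iy$, $\alpha\in\mathcal I$, satisfies
\[|\EE^z[Y]|\le\exp(C_0\,y^2n/r^2)\,\EE^\alpha|Y|,\]
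where $C_0$ does not depend on $Y$, $n$, $r$ or $z$.
\end{lemm}

\begin{proof}
We process vertices one at a time, starting with $0$. To process a vertex is to query the marks of all its edges. The next vertex is the first unprocessed one, in a fixed order, which is joined to $0$ by a path of queried edges whose marks have a common point. If there is none, the processed vertices form $\calW$ and the process $X^r$ is known. So $Y$ is determined by at most $N=\Delta n$ queries of distinct edges, and by adding useless queries we may assume there are exactly $N$. The answers are independent with law $\pi_\alpha$. Hence $\EE^\alpha[Y]=\int Y\,d\pi_\alpha^{\otimes N}$, which is a polynomial in $\alpha$.

The measures $\pi_z$ and $\pi_\alpha$ differ only at two atoms, whose $\pi_\alpha$-masses are bounded away from zero. Since $|a+ib|\le a\exp(b^2/2a^2)$ for $a>0$, we have $|\pi_z|\le\exp(Cy^2/r^2)\,\pi_\alpha$ as measures. Take the $N$-th tensor power.
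\end{proof}

\subsection{Proof of Theorem~\ref{theo:limit}}

We use the following consequence of Vitali's theorem. Suppose that functions $f_r$ are holomorphic and uniformly bounded on $\mathcal I+i(-y_0,y_0)$, that $f$ is real-analytic on $\mathcal I$, and that $f_r(\alpha)\to f(\alpha)$ for $\alpha<-T$. Then $f_r(0)\to f(0)$.

\smallskip
\emph{Step 1: the swept mass.} Fix $\theta>0$ and put
\[f_r(\alpha):=\cpr r\,\EE^\alpha\bigl[1-e^{-\theta|\calW|/r^2}\bigr]=\cpr r\,(1-e^{-\theta/r^2})\sum_{n\ge0}e^{-\theta n/r^2}\,\PP^\alpha(|\calW|>n).\]
Choose $y_0$ with $C_0y_0^2\le\theta/2$. By Lemma~\ref{lemm:complex} and \eqref{eq:Wtail}, the series defines a holomorphic function on $\mathcal I+i(-y_0,y_0)$, bounded by
\[\frac Cr\sum_{n\ge0}e^{-\theta n/2r^2}\bigl((n+1)^{-1/2}+r^{-1}\bigr)\le C .\]
For $\alpha<-T$, Lemma~\ref{lemm:sub} gives $f_r(\alpha)\to u_\alpha(T)$, because by \eqref{eq:Wtail} the event $\{|\calW|\le\delta r^2\}$ contributes $O(\sqrt\delta)$. The limit is analytic by Lemma~\ref{lemm:ODE}. Therefore
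\begin{equation}\label{eq:Laplace}
\cpr r\,\EE\bigl[1-e^{-\theta|\calW_{Tt_r}|/r^2}\bigr]\longrightarrow\bQ_T[1-e^{-\theta\mu(W)}]\qquad\text{for all }\theta>0 .
\end{equation}

By \eqref{eq:Lambert}, the limit tends to zero with $\theta$. So $\PP(|\calW_{Tt_r}|=\infty)=o(1/r)$. Covering a fixed time interval by $O(r)$ intervals of length $Tt_r$ shows that swept sets are almost surely finite, so that $X^r$ is well defined.

Consider the finite measures $(1-e^{-x})\,\cpr r\,\PP^0(r^{-2}|\calW|\in dx)$ on $[0,\infty]$. By \eqref{eq:Laplace}, their integrals against polynomials in $e^{-x}$ converge. The Stone--Weierstrass theorem gives
\begin{equation}\label{eq:mass}
\cpr r\,\EE^0[g(r^{-2}|\calW|)]\to\bQ_T[g(\mu(W))]
\end{equation}
for every continuous function $g$ on $[0,\infty]$ which vanishes near $0$.

\smallskip
\emph{Step 2: truncated test functions.} Let $k_M:\RR_+\to[0,1]$ be continuous, equal to $1$ on $[0,M]$ and to $0$ on $[2M,\infty)$. Define a continuous cutoff by
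\[\Gamma_M(X,x):=k_M(x)\,k_M\Bigl(\sup_{t\le T}\mathrm{height}(X_t)\Bigr).\]
Let $F$ be a test function, and now put $f_r(\alpha)=\cpr r\,\EE^\alpha[F\Gamma_M]$. Lemma~\ref{lemm:complex} with $n=\lceil2Mr^2\rceil$ and \eqref{eq:Wtail} show that these polynomials are uniformly bounded on $\mathcal I+i(-1,1)$. For $\alpha<-T$ they converge to $\bQ_T^\alpha[F\Gamma_M]$. In the continuum, $F\Gamma_M$ is a function of the marked ball $\calU_{2M+1}$, because $W$ is a subtree containing the root. Lemma~\ref{lemm:analytic} thus shows that $\bQ_T^\alpha[F\Gamma_M]$ is analytic in $\alpha$. We conclude that
\begin{equation}\label{eq:trunc}
\cpr r\,\EE^0[F\Gamma_M]\to\bQ_T[F\Gamma_M].
\end{equation}

\emph{Step 3: removal of the cutoff.} Choose $g$ as in \eqref{eq:mass} with $|F(X,x)|\le g(x)$. By \eqref{eq:mass}, and by \eqref{eq:trunc} applied to $g$,
\[\limsup_{r\to\infty}\ \cpr r\,\EE^0[|F|(1-\Gamma_M)]\le\bQ_T[g\,(1-\Gamma_M)].\]
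The right side tends to zero as $M\to\infty$, since $W$ is bounded almost everywhere. This proves the first statement of the theorem. The second follows because $|\calW|\ge|\calC_0|$, the map $X\mapsto\mu(X_0)$ is continuous, and $\bN(\sigma=1)=0$.\qed

\section{Proofs of the results for atypical times}\label{sec:log}

Put $H'_n=\inf\{t:|\calW_t|\ge n\}\le H_n$ and $H''_n=\inf\{t:\calC_t\not\subset\Lambda_{n^{1/4}}\}$. In this section, $\lambda=\lambda(n)$ is any sequence satisfying $c/\log n\le\lambda\le C$. We shall prove that
\begin{equation}\label{eq:goal}
\EE[e^{-\lambda H}]\sim\frac{\kappa}{\kappa+\lambda\log n}\qquad\text{for }H=H_n,\ H'_n,\ H''_n .
\end{equation}

\subsection{The upper bound: scales in series}

\begin{prop}\label{prop:upper}
The upper bound in \eqref{eq:goal} holds.
\end{prop}

\begin{proof}
We start with $H'_n$, and use the ghost field of \cite{AB}. Fix $\kappa'>\kappa$. Let $\beta>0$ be small, and set
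\[M=\beta^{-1}\log(1/\beta),\qquad r_j=M^j,\qquad\lambda_j=\beta/t_{r_j}=\beta\kappa\cpr r_j/2 .\]
Constants $C$ in this proof do not depend on $\beta$. Give each vertex an independent standard exponential label, constant in time, and call it \emph{$j$-green} if its label is at most $r_j^{-2}$. Let $A_j$ be the set of states in which the cluster of $0$ contains a $j$-green vertex, and let $\Theta_j$ be its hitting time. Then
\[U_j(t):=\PP(\Theta_j\le t)=\EE[1-e^{-|\calW_t|/r_j^2}],\]
and $U_j$ is subadditive by stationarity. Let $\mathbf e_j$ be an independent exponential time of rate $\lambda_j$, and put $\mathrm{cap}_j=\lambda_j\EE[e^{-\lambda_j\Theta_j}]=\lambda_j\EE[U_j(\mathbf e_j)]$. Let $u(T)$ be the solution of \eqref{eq:Lambert} with $\theta=1$. By \eqref{eq:Laplace}, with subadditivity providing domination,
\begin{equation}\label{eq:capj}
\mathrm{cap}_j\xrightarrow[j\to\infty]{}c(\beta):=\frac\kappa2\,\beta^2\int_0^\infty e^{-\beta T}u(T)\,dT .
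\end{equation}
Since $u(T)\sim T/\log T$ at infinity, we have $c(\beta)\sim\kappa/(2\log M)$ as $\beta\to0$.

Restrict the dynamics to a finite box, and record only the finitely many colours that will be used. This gives a finite reversible chain. The restriction decreases the hitting probabilities, and they converge to their true values as the box grows. All the bounds below are uniform in the box.

Let $h_j$ be the function of Lemma~\ref{lemm:cap} for $A_j$ and $\lambda_j$. Then $\calE(h_j,h_j)\le\mathrm{cap}_j$ and $\EE[h_j]\le\mathrm{cap}_j/\lambda_j$. If $i<j$, then $h_i=1$ on $A_j$, and Lemma~\ref{lemm:cap}(i) gives
\[\calE(h_j,h_i)=\lambda_j\EE[h_j(1-h_i)]\le\lambda_j\,\PP(\Theta_j\le\mathbf e_j,\ \Theta_i>0).\]
Condition on the vertex set $S$ of $\calC_0$ and on its labels, and suppose that $\Theta_i>0$. For $\Theta_j\le t$ to occur, some edge $(a,b)$ with $a\in S$ and $b\notin S$ must be refreshed before time $t$, and at some time before $t$ the vertex $b$ must be connected outside $S$ to a $j$-green vertex. These two events are independent of each other and of the conditioning. By \eqref{eq:conv},
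\[\PP(\Theta_j\le t,\ \Theta_i>0)\le\Delta\,t\,U_j(t)\,\EE\bigl[|\calC_0|e^{-|\calC_0|/r_i^2}\bigr]\le Cr_i\,t\,U_j(t).\]
If $\mathbf e'_j$ is an independent copy of $\mathbf e_j$, then $\EE[\mathbf e_jU_j(\mathbf e_j)]=\lambda_j^{-1}\EE[U_j(\mathbf e_j+\mathbf e'_j)]\le2\,\mathrm{cap}_j/\lambda_j^2$. Hence
\begin{equation}\label{eq:cross}
\calE(h_j,h_i)\le C\beta^{-1}M^{i-j}\,\mathrm{cap}_j\qquad(i<j).
\end{equation}

Let $j_1$ be the largest $j$ with $r_j^2\le n/\log n$, so that $j_1\sim\log n/(2\log M)$. Let $f$ be the average of the $h_j$ over $\sqrt{j_1}<j\le j_1$. Then $0\le f\le1$, $f=1$ on $A_{j_1}$, and $\EE[f]=o(1/\log n)$. By \eqref{eq:capj} and \eqref{eq:cross}, if $\beta$ is small enough and $n$ is large,
\[\calE(f,f)\le(1+o(1))\,\frac{c(\beta)}{j_1}\Bigl(1+\frac C{\log(1/\beta)}\Bigr)\le\frac{\kappa'}{\log n}.\]
Apply Lemma~\ref{lemm:cap}(i) to $A_{j_1}$, with parameter $\lambda$ and $g=s+(1-s)f$, where $s=\kappa'/(\kappa'+\lambda\log n)$. Since $g^2\le s^2+f$,
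\[\EE[e^{-\lambda\Theta_{j_1}}]\le\frac{(1-s)^2\kappa'}{\lambda\log n}+s^2+\EE[f]=s+o(1/\log n).\]
Now let the box grow. At time $H'_n$ the swept set contains a $j_1$-green vertex with probability at least $1-1/n$, given the dynamics. So $(1-1/n)\EE[e^{-\lambda H'_n}]\le\EE[e^{-\lambda\Theta_{j_1}}]$. As $\kappa'>\kappa$ was arbitrary, this proves the bound for $H'_n$, and hence for $H_n$.

For $H''_n$, fix $\eps>0$, and put $R=n^{1/4}$, $m=\lceil n^{1-\eps}\rceil$ and $B=\{\calC\not\subset\Lambda_R,\ |\calC|<m\}$. Then $H''_n\ge H_m\wedge H_B$, where $H_B$ is the hitting time of $B$. The event $B$ is decided by $\Delta m$ adaptive queries. With $p=p_c-m^{-1/2}$, the likelihood ratio $d\PP_{p_c}/d\PP_p$ of the answers has second moment $(1+1/(mp(1-p)))^{\Delta m}\le C$ under $\PP_p$. By Cauchy--Schwarz and \eqref{eq:tau},
\[\PP_{p_c}(B)\le C\,\PP_p(\calC\not\subset\Lambda_R)^{1/2}\le CR^d\exp(-cn^{\eps/4}).\]
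The event $B$ depends on at most $Cm^d$ edges. Lemma~\ref{lemm:cap}(i) with $g=\II_B$ gives $\EE[e^{-\lambda H_B}]\le(1+Cm^d/\lambda)\PP_{p_c}(B)=o(1/\log n)$. We conclude with the bound for $H_m$, letting $\eps\to0$.
\end{proof}

\subsection{A two-time estimate outside the scaling window}

Let $\omega^1,\omega^2$ be two percolations of parameter $p<p_c$, coupled so that the pairs $(\omega^1_e,\omega^2_e)$ are independent and identically distributed. Let $q\le p$ be the density of $\omega^0:=\omega^1\cap\omega^2$. Let $\calC^1$, $\calC^2$ and $K$ be the vertex sets of the clusters of $0$ in $\omega^1$, $\omega^2$ and $\omega^0$. In this subsection, $o(\cdot)$ refers to the limit $q\uparrow p_c$, \emph{uniformly in $p\in[q,p_c)$}.

\begin{prop}\label{prop:twotime}
We have
\[\frac{\EE[|\calC^1||\calC^2|]}{\chi(p)^2}\le(1+o(1))\,\frac{2p_c(1-p_c)}{\kappa\,(p_c-q)} .\]
\end{prop}

Write $m_p(K)=\EE[|\calC^1|\mid K]$. This function depends only on $p$ and $q$, since $(\omega^0,\omega^1)$ is the monotone coupling. The error terms will be controlled by
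\[\eta(q):=\chi(q)^{-1}\|\tau_q*D\|_\infty,\qquad D:=J*J*\tau*\tau*\tau .\]
For every $R$ we have $\|\tau_q*D\|_\infty\le\chi(q)\sup_{\Lambda_R^c}D+|\Lambda_R|\|D\|_\infty$, so \eqref{eq:conv} gives $\eta(q)=o(1)$. The proposition is an immediate consequence of \eqref{eq:chi} and the next two lemmas. The covering argument in the first one is modelled on the laces of Brydges and Spencer \cite{BS}.

\begin{lemm}\label{lemm:lace}
$\EE[|\calC^1||\calC^2|]\le\EE[m_p(K)^2]+o(\chi(q))\,\chi(p)^2$.
\end{lemm}

\begin{proof}
Let $x\in\calC^1$ and $y\in\calC^2$. Call an edge \emph{private} if it is open in $\omega^1$ only. Choose a simple $\omega^1$-open path $\gamma$ from $0$ to $x$ with as few private edges as possible. Two vertices of $\gamma$ which are separated along $\gamma$ by a private edge are then not connected in $\omega^0$.

Call \emph{piece} a connected component of the graph formed by the $\omega^2$-open edges which are not in $\gamma$. The \emph{span} of a piece meeting $\gamma$ is the part of $\gamma$ between its first and last vertices in that piece. The piece containing $y$ meets $\gamma$, since $y\in\calC^2$. Let $w$ be the first vertex of its span.

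Suppose first that $\gamma[0,w]$ has no private edge. Then $w\in K$. So $K$ is joined to $x$ in $\omega^1$ and to $y$ in $\omega^2$ by edge-disjoint paths, which can be chosen to use no edge with both ends in $K$. Given $K$, the edges which do not have both ends in $K$ are independent. By BKR, the expected number of such pairs $(x,y)$ is at most $\EE[m_p(K)^2]$.

Suppose now that $\gamma[0,w]$ has private edges. Each of them lies in the span of some piece, because an $\omega^2$-open path from $0$ to $w$ has to get past it. That piece is not the one containing $y$, whose span starts at $w$. Take a minimal family of pieces $P_1,\dots,P_k$ whose spans cover these edges. By minimality, each span contains a private edge $f_i$ of $\gamma[0,w]$ which lies in no other span of the family. Number them so that $f_1,\dots,f_k$ occur in this order. Write $\gamma[a_i,b_i]$ for the span of $P_i$, and set $a_{k+1}=w$. Then $b_i$ and $a_{i+1}$ both lie after $f_i$, and before $f_{i+1}$ if $i<k$. Let $e_i$ be the later of these two vertices, and put $e_0=a_1$. We have found the following edge-disjoint paths.
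\begin{itemize}
\item The path $\gamma[0,a_1]$. It is covered by no span, so it is $\omega^0$-open.
\item For each $i$, a path in $P_i$ from $a_i$ to $b_i$. It is $\omega^2$-open and not $\omega^0$-open.
\item For each $i$, the part of $\gamma$ from $e_{i-1}$ to the earlier of $b_i$ and $a_{i+1}$. It contains $f_i$.
\item For each $i$, the part of $\gamma$ between $b_i$ and $a_{i+1}$. If $b_i$ comes first, it lies in $\gamma[0,w]$ and is covered by no span, so it is $\omega^0$-open.
\item An $\omega^1$-open path from $e_k$ to $x$, and an $\omega^2$-open path from $w$ to $y$.
\end{itemize}
Split a simple $\omega^1$-open or $\omega^2$-open path at its first $\omega^0$-closed edge. This shows that such a path joins two given points $a,b$ with probability at most $\zeta(b-a)$, where $\zeta:=(p-q)\,\tau_q*J*\tau$. By BKR, for given vertices and given orders, the probability of the whole configuration is at most
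\[\tau_q(a_1)\,\tau_p(x-e_k)\,\tau_p(y-a_{k+1})\prod_{i=1}^kG_i,\]
where
\[G_i=\begin{cases}
\zeta(b_i-a_i)\,\zeta(b_i-e_{i-1})\,\tau_q(a_{i+1}-b_i)&\text{if $b_i$ comes first,}\\
\zeta(b_i-a_i)\,\zeta(a_{i+1}-e_{i-1})\,\tau(b_i-a_{i+1})&\text{otherwise.}
\end{cases}\]
Sum over $x$ and $y$, which gives $\chi(p)^2$. Then, for $i=k,\dots,1$, sum over $b_i$, $a_{i+1}$ and their order. By \eqref{eq:chi}, each of these sums gives a factor at most
\[\chi(q)\|\zeta*\zeta\|_\infty+\|\zeta*\tau*\zeta\|_\infty\le2(p-q)^2\chi(q)^2\eta(q)\le C\eta(q).\]
Finally sum over $a_1$ and $k$. The total is at most $\chi(q)\chi(p)^2\sum_{k\ge1}(C\eta(q))^k$.
\end{proof}

\begin{lemm}\label{lemm:linear}
We have
\[\frac{\EE[m_p(K)^2]}{\chi(p)^2}=(1+o(1))\,\frac{2p_c(1-p_c)}{\kappa\,(p_c-q)} .\]
\end{lemm}

\begin{proof}
We show that $m_p(K)$ is nearly proportional to $|K|$. Let $\partial K$ be the set of edges $(a,b)$ with $a\in K$ and $b\notin K$. Given $K$, each of them is $\omega^1$-open with probability $s_p:=(p-q)/(1-q)\le C/\chi(q)$, and the edges not touching $K$ are unconditioned. Define
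\[S_p:=\sum_{(a,b)\in\partial K}\chi_p^K(b)/\chi(p)\le\Delta|K| .\]

\emph{Step 1: reduction to $S_p$.} For $x\notin K$, let $N_x$ be the number of $\omega^1$-open edges $(a,b)\in\partial K$ such that $b$ is connected to $x$ in $\omega^1$ outside $K$. Then $x\in\calC^1$ exactly when $N_x\ge1$, and $0\le N_x-\II\{N_x\ge1\}\le N_x(N_x-1)$. Applying \eqref{eq:treegraph} twice,
\begin{align*}
\EE\sum_xN_x(N_x-1)&\le s_p^2\sum_{a\sim b,\ a'\sim b'}\PP(a,a'\in K)\,\chi(p)\,\tau*\tau(b-b')\\
&\le s_p^2\,\chi(q)\chi(p)\,(\tau_q*\tau_q*J*J*\tau*\tau)(0)\le C\eta(q)\chi(p).
\end{align*}
Therefore
\begin{equation}\label{eq:step1}
0\le\frac{|K|}{\chi(p)}+s_pS_p-\frac{m_p(K)}{\chi(p)},\quad\text{and this quantity has expectation }o(1).
\end{equation}
In particular $m_p(K)/\chi(p)\le C|K|/\chi(q)$.

\smallskip
\emph{Step 2: $S_p$ hardly depends on $p$.} Define $S_p^R\ge S_p$ by replacing $K$ with $K\cap(b+\Lambda_R)$ in $\chi_p^K(b)$. By BKR, this increases the term of $(a,b)$ by at most $\sum_{z\in K\setminus(b+\Lambda_R)}\tau(z-b)$. By \eqref{eq:treegraph} and \eqref{eq:conv},
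\[\EE[S_p^R-S_p]\le\chi(q)\sum_{z\notin\Lambda_R}(J*\tau*\tau)(z)\,\tau(z)\le C\chi(q)R^{6-d}.\]
For fixed $R$, only finitely many sets occur in $S_p^R$, up to translation. So \eqref{eq:IIC} gives $|S_p^R-S_{p'}^R|\le o(1)|K|$ for $p,p'\in[q,p_c)$. Letting $q\uparrow p_c$ and then $R\to\infty$, we get
\begin{equation}\label{eq:step2}
\sup_{p,p'\in[q,p_c)}\EE|S_p-S_{p'}|=o(\chi(q)).
\end{equation}

\emph{Step 3: one value of $p$ inside the scaling window.} Define $r$ by $q=p_c-3\eps_r$, and let $p'=p_c-2\eps_r$. Obtain two percolations $\tilde\omega^1,\tilde\omega^2$ of parameter $p'$ by two independent sprinklings of $\omega^0$, and let $\tilde\calC^1,\tilde\calC^2$ be their clusters of $0$. Their union has density $p_c-\eps_r+O(r^{-2})$. Give each edge the mark which follows $\tilde\omega^1$ on $[0,1)$, $\omega^0$ on $[1,2)$ and $\tilde\omega^2$ on $[2,3]$. Proposition~\ref{prop:frag} applies with $\nu=\delta_\emptyset+\delta_{[0,1)}+\delta_{[2,3]}$. The convergence extends to first and second moments of the three masses. Indeed, by \eqref{eq:treegraph} and \eqref{eq:conv}, the rescaled size $V$ of the cluster of the union satisfies $r\EE[V^3]\le C$ and $r\EE[V\wedge\delta]\le C\sqrt\delta$.

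In the limit, $X_{3/2}$ has law $\bN^{-3}$, and (B2) gives $\bN^{-3}[\sigma]=1/3$ and $\bN^{-3}[\sigma^2]=1/27$. Thus
\begin{equation}\label{eq:moments}
\chi(q)\sim\frac r{3\cpr},\qquad\frac{\EE|K|^2}{\chi(q)^2}\sim\frac{\cpr r}3=\frac{2p_c(1-p_c)}{\kappa\,(p_c-q)} .
\end{equation}
By (B3), given $X_{3/2}$, the trees $X_0$ and $X_3$ are obtained by independent graftings of intensity $\mu\otimes\bN^{-2}$. So their masses are conditionally independent, with conditional mean $\frac32\mu(X_{3/2})$. In the discrete model, Jensen's inequality and conditional independence given $\omega^0$ then yield
\[\EE\bigl[(m_{p'}(K)-\tfrac32|K|)^2\bigr]\le\EE\bigl[(|\tilde\calC^1|-\tfrac32|K|)(|\tilde\calC^2|-\tfrac32|K|)\bigr]=o(r^3).\]
It follows that $\EE|m_{p'}(K)-\frac32|K||=o(r)$. Indeed, the event $\{|K|\le\delta r^2\}$ contributes at most $C\sqrt\delta\,r$, since $m_{p'}(K)\le C|K|$. On its complement, which has probability $O(1/r)$, we use Cauchy--Schwarz.

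\smallskip
\emph{Step 4: conclusion.} Both $\chi(p')$ and $1/s_{p'}$ are of order $r$, as is $\chi(q)$. Step~3 and \eqref{eq:step1} for $p'$ show that $S_{p'}$ is within $o(\chi(q))$, in $L^1$, of a deterministic multiple of $|K|$. By \eqref{eq:step2}, so is $S_p$. By \eqref{eq:step1} for $p$, the variable $m_p(K)/\chi(p)$ is then within $o(1)$, in $L^1$, of a deterministic multiple of $|K|$. Its expectation is $1$, so
\[Y:=\frac{m_p(K)}{\chi(p)}-\frac{|K|}{\chi(q)}\qquad\text{satisfies}\qquad\EE|Y|=o(1).\]
Moreover $|Y|\le C|K|/\chi(q)$, so $\EE|Y|^3\le C\chi(q)^2$ by \eqref{eq:treegraph}. Hence $\EE[Y^2]\le(\EE|Y|\,\EE|Y|^3)^{1/2}=o(\chi(q))$. Together with \eqref{eq:moments}, this proves the lemma.
\end{proof}

\subsection{The lower bound}

\begin{prop}\label{prop:lower}
The lower bound in \eqref{eq:goal} holds.
\end{prop}

\begin{proof}
It is enough to treat $H_n$ and $H''_n$. Let $A$ be the corresponding event, $\{|\calC|\ge n\}$ or $\{\calC\not\subset\Lambda_{n^{1/4}}\}$. In both cases $\EE_{p_c}[|\calC|;A^c]\le C\sqrt n$, by \eqref{eq:conv} or \eqref{eq:tau}. Put $\delta=1/(\sqrt n\log n)$ and $p=(1-\delta)p_c$. Let $f(\omega)$ be the expected size of the cluster of $0$ after each open edge of $\omega$ is deleted independently with probability $\delta$, and let $g=f\II_A$. Since $f\le|\calC|$ and $\EE[f]=\chi(p)\ge c\sqrt n\log n$, we have $\EE[g]\sim\chi(p)$.

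Performing the deletions independently in $\omega_0$ and in $\omega_t$ produces a pair $(\omega^1,\omega^2)$ as in Proposition~\ref{prop:twotime}. It satisfies $\EE[f(\omega_0)f(\omega_t)]=\EE[|\calC^1||\calC^2|]$, and
\[q=(1-\delta)^2\bigl(p_c-p_c(1-p_c)(1-e^{-t})\bigr).\]
Fix $\eps>0$. There is therefore $t_0>0$ such that, for large $n$ and all $t\le t_0$,
\[\frac{\EE[g(\omega_0)g(\omega_t)]}{\EE[g]^2}\le\frac{2(1+\eps)}{\kappa\,\max(\delta,\,1-e^{-t})}.\]
By \eqref{eq:Fourier}, the covariance of $g(\omega_0)$ and $g(\omega_t)$ is nonnegative, and for $t\ge t_0$ it is at most $e^{t_0-t}$ times its value at $t_0$. Hence, for large $n$,
\[\frac1{\EE[g]^2}\int_0^\infty\mathrm{Cov}(g(\omega_0),g(\omega_t))\,dt\le\frac{2(1+\eps)}\kappa\log\frac1\delta+O(1)\le\frac{1+2\eps}\kappa\log n .\]
Replace $g$ by its conditional expectation given the finitely many edges on which $A$ depends. It still vanishes outside $A$, its mean is unchanged, and by \eqref{eq:Fourier} its covariances do not increase. Lemma~\ref{lemm:cap}(ii) now gives $\EE[e^{-\lambda H}]\ge(1+(1+2\eps)\lambda\log n/\kappa)^{-1}$.
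\end{proof}

\subsection{Proofs of Theorem~\ref{theo:log} and Corollary~\ref{coro}}

\begin{proof}[Proof of Theorem~\ref{theo:log}]
Propositions~\ref{prop:upper} and~\ref{prop:lower} prove \eqref{eq:goal}. With $\lambda$ fixed, it says that the Laplace transform of the measure $\log n\cdot\PP(H\in dt)$ converges to $\kappa/\lambda$, which is that of $\kappa\,dt$. The continuity theorem for Laplace transforms gives $\log n\cdot\PP(H\le T)\to\kappa T$. These are the three asymptotics of the theorem, with $n=R^4$ for the last one. With $\lambda=s/\log n$, \eqref{eq:goal} gives $\EE[e^{-sH_n/\log n}]\to\kappa/(\kappa+s)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro}]
(i) By \eqref{eq:Fourier}, the conditional probability is nonincreasing in $s_n$. For $s_n=Tt_{\sqrt n}$, Theorem~\ref{theo:limit} shows that it converges to $\bQ_T(\mu(X_T)\ge1\mid\mu(X_0)\ge1)$. This tends to $1$ as $T\to0$, by Lemma~\ref{lemm:restrict} and right-continuity. It tends to $0$ as $T\to\infty$, because Theorem~\ref{theo:continuum}(iv) gives
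\[\bQ_T\bigl[(1-e^{-\mu(X_0)/2})(1-e^{-\mu(X_T)/2})\bigr]=T+2-\sqrt{(T+2)^2-2}\to0 .\]

(ii) This is the exponential limit for $H_n$, with $n=\lfloor e^{xT}\rfloor+1$.

(iii) If the integral converges, apply Theorem~\ref{theo:log} on the intervals $[k,k+1]$ and use the Borel--Cantelli lemma. If it diverges, let $E_k$ be the event that $|\calC_t|\ge e^{\psi(k+1)}$ for some $t\in[k,k+1]$, so that $\sum_k\PP(E_k)=\infty$. By the Markov property and \eqref{eq:Fourier}, for $j<k$ the covariance of $\II_{E_j}$ and $\II_{E_k}$ is at most $e^{-(k-j-1)}(\PP(E_j)\PP(E_k))^{1/2}$. So the variance of $\sum_{k\le N}\II_{E_k}$ is at most a constant times its mean. By Chebyshev's inequality, infinitely many $E_k$ occur almost surely.
\end{proof}

\section{Perspectives}\label{sec:persp}

The dimension and the range enter our arguments only through static results. Theorems~\ref{theo:limit} and~\ref{theo:log} therefore extend to the nearest-neighbour lattice in any dimension $d>6$ for which \eqref{eq:tau}--\eqref{eq:IIC} and Theorem~\ref{theo:static} are available. In dimension six we expect the same limit process, with logarithmic corrections in the normalizations. These corrections should change the power of the logarithm in Theorem~\ref{theo:log}.

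The proof of Proposition~\ref{prop:upper} shows that successive scales behave like equal resistances in series. This suggests that $\log|\calC_t|$, observed with the clock $\int_0^t|\calC_s|^{1/2}ds$ and rescaled diffusively, converges to a reflected Brownian motion, and that real time becomes its local time at zero. The exponential law in Theorem~\ref{theo:log} agrees with this picture, but we have not proved it.

Finally, Lemma~\ref{lemm:complex} uses no geometry. It needs only that a change of order $n^{-1/2}$ in the edge density is the one which affects clusters of $n$ vertices. It may thus help to pass from a static limit to a dynamical one in other mean-field models.

\end{document}
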